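\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Multi-Commodity Flow Diffusion under Arbitrary Convex Constraints in Near-Linear Time}
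\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Flow diffusion spreads mass over a graph at the least electrical energy, subject to a limit on what each vertex may hold. Chen, Peng and Wang solved it in nearly linear time for one commodity and one inequality per vertex. Later work reached almost-linear time for all single-commodity convex flows, but these methods do not cover commodities that share a constraint.

We give a high-accuracy algorithm for $k$ commodities coupled at the vertices by arbitrary convex constraints and costs. It runs in time $\Otil(Mk^3\log(1/\eps))$, where $M$ is the number of edges plus the total barrier parameter of the constraints. The best bound we know of was $M^{3/2}\operatorname{poly}(k)$. Dually, a Laplacian form on vector-valued potentials plus convex vertex terms can be minimized in nearly linear time. The restriction to a single Laplacian is essential: three commodities with separate Laplacians already encode general linear programming.

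The algorithm uses no recursion on graphs, no sparsification and no acceleration. It interleaves cycle updates on a random spanning tree with Newton steps that are propagated lazily through a top tree. A viscosity term in the potential function pays for the propagation.
\end{abstract}

\tableofcontents

\section{Introduction}

Diffusions are used to find clusters in a graph and to propagate labels over it. Those based on random walks are linear, and Laplacian solvers compute them in nearly linear time~\cite{ST14}. Fountoulakis, Wang and Yang~\cite{FWY20} introduced the nonlinear \emph{flow diffusion}, in which mass travels as a cheapest flow until no vertex exceeds its capacity. Chen, Peng and Wang~\cite{CPW21} solved its $\ell_2$ version in time $O(m\log^8 n\log(1/\eps))$. Up to logarithms, then, one inequality per vertex can be added to a Laplacian system for free.

Which other constraints are free? If every vertex carries a scalar, the almost-linear time algorithm for convex flows~\cite{CKLPPS22} shows that all of them are, up to a factor $m^{o(1)}$. Many uses of diffusion need a vector at each vertex, however. Several seed sets may compete for the same capacity, a label may be a distribution over classes, or each vertex may hold a statistical model. Such problems lie close to multi-commodity flow, which is as hard as general linear programming~\cite{DKZ22}. We show that convex constraints at the vertices nevertheless remain free, in every dimension.

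\subsection{Flow Diffusion with Several Commodities}

Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m\ge1$ edges and resistances $r_e>0$. Orient the edges arbitrarily. A flow of $k$ commodities assigns a vector $f_e\in\R^k$ to each edge, and $(B^\top f)_v\in\R^k$ denotes its net inflow at $v$. Vertex $v$ starts with mass $s_v\in\R^k$.

Constraints are given as \emph{blocks}. Block $i$ sits at a vertex $v(i)$. It consists of a bounded open convex set $K_i$ of dimension $O(k)$, a linear map $A_i$ into $\R^k$, and a cost vector $c_i$. A vertex may have any number of blocks. The problem is
\begin{equation}\label{eq:main}
\begin{aligned}
\min_{f,y}\quad &\EE(f,y):=\frac12\sum_{e\in E} r_e\norm{f_e}_2^2+\sum_i\ip{c_i}{y_i}\\
\text{s.t.}\quad & s_v+(B^\top f)_v=\sum_{i:\,v(i)=v}A_iy_i\quad (v\in V),\qquad y_i\in\overline{K_i}.
\end{aligned}
\end{equation}
Convex costs are included by taking $K_i$ to be a truncated epigraph. We write $\EE^*$ for the optimal value. A feasible point is \emph{strictly feasible} if $y_i\in K_i$ for all $i$.

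As usual in interior point methods, each $K_i$ comes with a $\nu_i$-self-concordant barrier $\psi_i$. For instance, a polytope with $q$ facets has one with $\nu_i=q$, and a ball has one with $\nu_i=1$. The size of an instance is
\[
M:=m+\sum_i\nu_i .
\]
An \emph{evaluation} returns the value, gradient and Hessian of one barrier at one point.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Consider an instance of~\eqref{eq:main} in which the ratio of any two resistances is polynomially bounded. Suppose we are given $\eps\in(0,1/2)$, numbers $D>0$ and $U\ge1$, and a strictly feasible point $(f^0,y^0)$ with
\[
\EE(f^0,y^0)-\EE^*\le D,\qquad \psi_i(y_i^0)-\min\psi_i\le\nu_i\ln U\quad\text{for all } i.
\]
With high probability, Algorithm~\ref{alg:main} returns a strictly feasible point of value at most $\EE^*+\eps D$. It uses $\Otil(M\log(U/\eps))$ evaluations and $\Otil(Mk^3\log(U/\eps))$ further time.
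\end{theorem}

Here $\Otil$ hides factors polylogarithmic in $M$ and in $\log(U/\eps)$. For $k\ge2$, the best earlier bound we know of comes from path following. It takes $\Otil(\sqrt M)$ Newton steps, each a block diagonally dominant system~\cite{KLPSS16}, for a total of about $M^{3/2}\operatorname{poly}(k)$.

Our first application is the direct analogue of flow diffusion for $k$ seed sets that share the sink capacities.

\begin{corollary}\label{cor:compete}
Let $s_v\in\mathbb Z_{\ge0}^k$ and $t_v\in\mathbb Z_{>0}$. Suppose every commodity has positive total mass, and the total mass is less than $\sum_vt_v$. Suppose these numbers, the $r_e$ and the $1/r_e$ are polynomially bounded. Then the problem
\[
\min_f\ \frac12\sum_e r_e\norm{f_e}_2^2\quad\text{s.t.}\quad y_v:=s_v+(B^\top f)_v\ge0,\quad \ip{\mathbf 1}{y_v}\le t_v\quad(v\in V)
\]
can be solved within a factor $1+\eps$, with high probability, in time $\Otil((m+nk)k^3\log(1/\eps))$.
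\end{corollary}

The second application is the dual problem on potentials. Block $i$ defines the convex function $\zeta_i(x)=\max_{y\in\overline{K_i}}\bigl(\ip{A_iy}{x}-\ip{c_i}{y}\bigr)$ on $\R^k$.

\begin{corollary}\label{cor:potential}
Let $x^*\in(\R^k)^V$ minimize
\begin{equation}\label{eq:potential}
\frac12\sum_{e=uv}\frac{\norm{x_u-x_v}_2^2}{r_e}+\frac\lambda2\sum_v\norm{x_v}_2^2+\sum_i\zeta_i(x_{v(i)}),
\end{equation}
where $\lambda>0$. Suppose we are given points $y_i^0\in K_i$ satisfying the barrier condition of Theorem~\ref{thm:main}. Suppose that $U$, $\lambda^{\pm1}$, $r_e^{\pm1}$, and the values $\norm{A_iy}_2$ and $|\ip{c_i}{y}|$ on $K_i$ are polynomially bounded. Then with high probability we can find $x$ with $\norm{x-x^*}_2\le\eps$, using $\Otil(M\log(1/\eps))$ evaluations and $\Otil(Mk^3\log(1/\eps))$ further time.
\end{corollary}

An interval block gives a hinge loss, so~\eqref{eq:potential} covers graph-regularized multi-task support vector machines~\cite{EMP05}. Hard constraints enter as exact penalties. For example, $\Lambda$ times the $\ell_1$ distance from $x$ to the probability simplex equals
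\[
\max\{\ip yx-c:\ \norm y_\infty\le\Lambda,\ \max_jy_j\le c\le2\Lambda\},
\]
which is a single block with $\nu=O(k)$. This covers Laplacian label propagation with simplex-valued labels.

All commodities in~\eqref{eq:main} see the same resistances. This cannot be dropped without a comparable advance for general linear programs.

\begin{proposition}\label{prop:hard}
Given a system of linear inequalities with $N$ nonzero coefficients, one can construct in $O(N)$ time three unweighted graphs on a common vertex set, with Laplacians $L_1,L_2,L_3$, and polyhedra $X_v\subseteq\R^3$ of constant complexity, with the following property. The system is feasible if and only if some $x\in\prod_vX_v$ has $\sum_{j=1}^3(x^j)^\top L_jx^j=0$, where $x^j$ is the $j$-th coordinate of $x$.
\end{proposition}

Theorem~\ref{thm:main} has three limitations. It counts exact arithmetic operations, and like~\cite{CPW21} we do not study numerical stability. Its logarithmic factors are large, so for $k=1$ it gives a different algorithm but not a faster one. Finally, it treats only the $\ell_2$ energy and is not strongly local.

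\subsection{Related Works}

\textbf{Diffusion with one commodity.}
After~\cite{CPW21}, the algorithm of~\cite{CKLPPS22} handled arbitrary convex edge costs in $m^{1+o(1)}$ time. A scalar vertex term is the cost of an edge to an added vertex, so it is a special case. That algorithm has since been dualized and simplified~\cite{BCKLMPS24,KMPS26,LW26} and applied to hypergraph Laplacians~\cite{Yos26}. Another recent line speeds up the local computation of PageRank-type diffusions~\cite{WY26,Zho26,LXYZ26}. All of these problems have one scalar per vertex.

\textbf{Several commodities.}
Coupling on the edges is hard. Two-commodity flow with shared edge capacities is complete for linear programming~\cite{DKZ22}. Two-commodity Laplacians with matrix-valued edge weights are complete for linear systems~\cite{KZ17}. Chen and Ye~\cite{CY24} obtain almost-linear time for $\ell_{q,p}$ flows with fixed demands, where iterative refinement decouples the commodities. For general sums of low-dimensional convex functions, nearly linear \emph{oracle} complexity is known~\cite{DJLPY22}, but not nearly linear time.

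\textbf{Ideas we build on.}
Random cycle updates on a low-stretch tree are due to Kelner, Orecchia, Sidford and Zhu~\cite{KOSZ13}. Measuring barrier progress in $\ell_1$, and playing a random tree against an unknown optimal solution, come from~\cite{CKLPPS22}. Dong, Lee and Ye~\cite{DLY21} represent an interior point iterate implicitly along a separator hierarchy, in order to solve linear programs of small treewidth. They follow the central path and detect large changes by sketching. We use a similar representation, but take greedy steps and amortize by viscosity.

\subsection{Future Directions}

\textbf{Other norms.}
We do not know whether Theorem~\ref{thm:main} extends to the energy $\sum_er_e\norm{f_e}_2^p$. Our cycle updates rely on tree edges having constant curvature.

\textbf{Locality.}
It would be useful to compute the diffusion of Corollary~\ref{cor:compete} in time that depends only on the region reached by the mass.

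\section{Technical Overview}

We minimize the barrier function $\Phi_\mu=(\EE-\EE^*)/\mu+\sum_i\psi_i$ and halve $\mu$ whenever progress stops. The work is done in \emph{rounds}. While $\EE-\EE^*\ge8M\mu$, a round lowers $\Phi_\mu$ by $M/\operatorname{polylog}M$ with probability at least $1/2$. A round consists of $\Otil(M)$ steps, each of amortized cost $\Otil(k^3)$.

\subsection{Comparison with the Single-Commodity Algorithm}

The algorithm of~\cite{CPW21} eliminates trees and then compresses the convex function left at each root. The compressed function needs to be correct only up to a constant dilation about the current point. On the line, logarithmically many pieces suffice for this. In three or more dimensions the current point may be the apex of a cone with many facets. A cone is invariant under dilation, so it cannot be simplified at all, and the recursion does not shrink the instance.

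We therefore compress only quadratic models, for which elimination is exact, and we refresh these models as the point moves. Table~\ref{tab:compare} lists the corresponding parts of the two algorithms.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & Chen, Peng and Wang~\cite{CPW21} & This paper\\
\hline
Graph approximation & $j$-tree sparsifier & Random majorant\\
\hline
Constraints & Eliminated and compressed & Lazy quadratic models\\
\hline
Numerical method & Accelerated recursion & Cycle and cluster steps\\
\hline
\end{tabular}
\caption{The two diffusion algorithms.}\label{tab:compare}
\end{table}

\subsection{Random Majorants}

A round samples a low-stretch spanning tree $T$ for the lengths $\ell_e=\sqrt{r_e/\mu}$. These lengths do not depend on the constraints or on the current point. We then multiply the curvature of each off-tree edge by its stretch. The resulting function $F$ lies above $\Phi_\mu$, and in expectation it still allows a large decrease.

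The gain is a bound that holds for \emph{every} change of flow: rerouting it along $T$ costs $\sum_e\str(e)\ell_e\norm{\Delta f_e}_2$, which Cauchy--Schwarz controls by the curvature of $F$. We may therefore use the same tree adaptively for the whole round.

\subsection{Lazy Newton Steps and Viscosity}

Every feasible change is a sum of fundamental cycles and of a change that involves only blocks and tree edges. Cycles are handled by sampling, as in~\cite{KOSZ13}. For the second part we use a top tree. Each of its clusters interacts with the rest through $O(k)$ numbers, and has an $O(k)$-dimensional space of internal moves. If none of these spaces offers a good step, the tree part of the gradient is small against the $\ell_1$ norm. This is the norm in which barriers guarantee progress.

A step in a cluster may change all of its variables, so we store it as a pending vector. We pass this vector to the children only when its norm exceeds a threshold. The difficulty is that $t$ aligned steps gain only $t$, yet they create a displacement of squared norm $t^2$, which can force $t^2$ such operations.

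To pay for these, we add to the objective a small multiple of each cluster's squared displacement since it was last visited. We call this term \emph{viscosity}. Passing a pending vector down releases the viscosity of that cluster, and the release pays for the operation. The coefficient is the inverse of the height of the top tree, so all levels together at most double the curvature.

\section{Preliminaries}

\paragraph{Self-concordance.}
For a standard self-concordant function $\phi$, let $\norm{\Delta}_z^2=\Delta^\top\nabla^2\phi(z)\Delta$, with dual norm $\norm\cdot_z^*$. Let $\omega(\rho)=\rho-\ln(1+\rho)$. Barriers plus linear functions, and positive definite quadratics, are of this kind.

\begin{fact}[\cite{NN94,Nes04}]\label{fact:sc}
Let $z$ be in the domain of $\phi$, let $\hat\phi$ be the second-order Taylor polynomial of $\phi$ at $z$, and let $\rho=\norm{z'-z}_z$.
\begin{enumerate}
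\item If $\rho\le1/4$, then $z'$ is in the domain, and
\[
\norm{\cdot}_z\le2\norm{\cdot}_{z'},\qquad \norm{\nabla\phi(z')-\nabla\hat\phi(z')}_z^*\le2\rho^2,\qquad |\phi(z')-\hat\phi(z')|\le\rho^3.
\]
\item For all $z'$ in the domain, $\phi(z')\ge\phi(z)+\ip{\nabla\phi(z)}{z'-z}+\omega(\rho)$.
\item If $\phi$ is a $\nu$-barrier, then $\nu\ge1$. For $z'$ in the closure of its domain and $0\le t<1$, we have $\phi(z+t(z'-z))\le\phi(z)-\nu\ln(1-t)$.
\end{enumerate}
\end{fact}

Item 1 follows by integrating the standard bounds $(1-\rho)^2\nabla^2\phi(z)\preceq\nabla^2\phi(z')\preceq(1-\rho)^{-2}\nabla^2\phi(z)$. We also use the elementary inequality
\begin{equation}\label{eq:omega}
\beta\rho-\omega(\rho)\le-\beta-\ln(1-\beta)\le\beta^2\qquad(\rho\ge0,\ 0\le\beta\le1/2).
\end{equation}

\paragraph{Spanning trees.}
Given lengths $\ell_e$ and a spanning tree $T$, let $d_e$ be the length of the path in $T$ between the ends of $e$. Put $\str(e)=\max\{1,d_e/\ell_e\}$.

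\begin{fact}[\cite{BEGL19}]\label{fact:tree}
For lengths of polynomially bounded ratio, one can sample in $\Otil(m)$ time a spanning tree with $\E[\str(e)]\le\alpha$ for every edge $e$, where $1\le\alpha=O(\log^3M)$.
\end{fact}

The construction in~\cite{BEGL19} is stated for the distributed model. It consists of polylogarithmically many rounds of shortest-path computations, which gives the sequential time above.

\paragraph{Top trees.}
A \emph{cluster} of a tree is a connected set $a$ of edges. Its \emph{boundary} $\partial a$ consists of the vertices that touch edges both inside and outside $a$. The other vertices that $a$ touches are \emph{interior} to it.

\begin{fact}[\cite{AHLT05}]\label{fact:top}
For a tree with $N$ edges, one can build in $\Otil(N)$ time a rooted binary hierarchy of clusters of height $O(\log N)$. The root is the whole tree, the leaves are single edges, the children of a cluster partition it, and every cluster has at most two boundary vertices.
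\end{fact}

\section{The Main Algorithm: Proving Theorem~\ref{thm:main}}

Normalize the barriers so that $\min\psi_i=0$. For a strictly feasible $z=(f,y)$, define
\[
\Phi_\mu(z)=\frac{\EE(z)-\EE^*}{\mu}+\sum_i\psi_i(y_i)\ \ge0 .
\]
The algorithm uses only differences of $\Phi_\mu$ at a fixed $\mu$, so it needs neither $\EE^*$ nor the minima of the barriers. Set $\delta=1/(16\alpha)$. In the running times below, a term $\Otil(k^3X)$ includes $\Otil(X)$ evaluations.

\begin{lemma}\label{lem:round}
The randomized procedure $\textsc{Round}(z,\mu)$ (Algorithm~\ref{alg:round}) takes a strictly feasible $z$ and returns a strictly feasible $z'$ such that:
\begin{enumerate}
\item $\Phi_\mu(z')\le\Phi_\mu(z)$, and the time spent is $\Otil\bigl(k^3(M+\Phi_\mu(z)-\Phi_\mu(z'))\bigr)$;
\item if $\EE(z)-\EE^*\ge8M\mu$, then $\Phi_\mu(z')\le\Phi_\mu(z)-\delta M$ with probability at least $1/2$.
\end{enumerate}
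\end{lemma}

\begin{algorithm}
\caption{Solving Problem~\eqref{eq:main}}\label{alg:main}
\begin{algorithmic}[1]
\State $z\gets(f^0,y^0)$, \ $\mu\gets D/(8M)$
\For{$\lceil\log_2(1/\eps)\rceil$ stages}
  \State $\mu\gets\mu/2$
  \Repeat
    \State $z'\gets\textsc{Round}(z,\mu)$
    \State If $\Phi_\mu(z')\le\Phi_\mu(z)-\delta M$, accept and set $z\gets z'$. Otherwise reject.
  \Until{$\lceil C\log(M\log(U/\eps))\rceil$ consecutive calls were rejected}
\EndFor
\State \Return $z$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a stage \emph{correct} if it ends with $\EE(z)-\EE^*\le8M\mu$. The starting point satisfies this inequality, and its potential is at most $8M+M\ln U$. Halving $\mu$ raises the potential by $(\EE(z)-\EE^*)/\mu$. This is at most $8M$ at the start and after every correct stage.

Up to the end of the first incorrect stage, the accepted calls therefore lower the potential by $O(M\log(U/\eps))$ in total. There are $O(\alpha\log(U/\eps))$ of them, and this also bounds the number of pairs $(z,\mu)$ that are tried. Suppose such a pair has $\EE(z)-\EE^*\ge8M\mu$. By Lemma~\ref{lem:round}, it ends the stage with probability at most $(M\log(U/\eps))^{-\Omega(C)}$. For a large constant $C$, a union bound shows that all stages are correct with high probability.

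In that case the final gap is at most $8M\mu\le\eps D$. A rejected call lowers the potential by less than $M$, so it costs $\Otil(Mk^3)$. Summing item 1 of Lemma~\ref{lem:round} over all calls gives the running time.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Fix $\mu$, and write $z^0=(f^0,y^0)$ for the input of the round. Let $\ell_e=\sqrt{r_e/\mu}$, and sample $T$ by Fact~\ref{fact:tree}. For $e\notin T$ put $w_e=\str(e)\ell_e^2$. Define
\[
F(z)=\Phi_\mu(z)+\frac12\sum_{e\notin T}(w_e-\ell_e^2)\norm{f_e-f_e^0}_2^2,\qquad \tau=\sum_{e\notin T}\str(e).
\]
Then $F\ge\Phi_\mu$ and $F(z^0)=\Phi_\mu(z^0)$. We rely on three lemmas, proved in Sections~\ref{sec:majorant}, \ref{sec:ds} and~\ref{sec:progress} respectively.

\begin{lemma}\label{lem:majorant}
Suppose $\EE(z^0)-\EE^*\ge8M\mu$. With probability at least $3/4$, we have $\tau\le8\alpha M$, and some strictly feasible $z^\dagger$ satisfies $F(z^\dagger)\le F(z^0)-2\delta M$.
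\end{lemma}

\begin{lemma}\label{lem:ds}
There is a data structure, built in time $\Otil(Mk^3)$, whose state has a potential $\Psi$ that initially equals $F(z^0)$. It supports two operations.
\begin{enumerate}
\item \textsc{Step} lowers $\Psi$ by some amount $X\ge0$, in time $\Otil(k^3(1+X))$.
\item \textsc{Finish} returns a strictly feasible $z$ with $F(z)\le\Psi$, in time $\Otil(Mk^3)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:progress}
There is a number $\kappa=1/\operatorname{polylog}M$ with the following property. Suppose $\tau\le8\alpha M$, and $\Psi\ge F(z^\dagger)+\delta M$ for some strictly feasible $z^\dagger$. Then, conditioned on the current state, the next \textsc{Step} satisfies $\E[\min\{X,\delta M\}]\ge\kappa$.
\end{lemma}

\begin{algorithm}
\caption{$\textsc{Round}(z^0,\mu)$}\label{alg:round}
\begin{algorithmic}[1]
\State Sample $T$, and build the data structure of Lemma~\ref{lem:ds} for $F$
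\State Call \textsc{Step} $J=\lceil8\delta M/\kappa\rceil$ times
\State \Return \textsc{Finish}
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
The output satisfies $\Phi_\mu(z')\le F(z')\le\Psi\le\Phi_\mu(z^0)$. The total decrease of $\Psi$ is thus at most that of $\Phi_\mu$, and item 1 follows from Lemma~\ref{lem:ds}.

For item 2, condition on the event of Lemma~\ref{lem:majorant}. Let $t^*$ be the first step after which $\Psi\le F(z^0)-\delta M$, or $J$ if there is no such step. Lemma~\ref{lem:progress} applies to each of the first $t^*$ steps. Their truncated decreases $\min\{X,\delta M\}$ sum to at most $2\delta M$, so $\kappa\,\E[t^*]\le2\delta M$. By Markov's inequality, $t^*=J$ has probability at most $1/4$. The round therefore succeeds with probability at least $(3/4)^2>1/2$.
\end{proof}

\section{Random Majorants}\label{sec:majorant}

\begin{proof}[Proof of Lemma~\ref{lem:majorant}]
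Let $z^*=(f^*,y^*)$ be an optimal solution, chosen independently of $T$. Let $g=(\EE(z^0)-\EE^*)/\mu\ge8M$. First-order optimality of $z^*$ gives
\[
\sum_e\ell_e^2\norm{f_e^*-f_e^0}_2^2\le2g.
\]
By Fact~\ref{fact:tree} and two applications of Markov's inequality, with probability at least $3/4$ we have both
\[
\tau\le8\alpha M\qquad\text{and}\qquad\sum_{e\notin T}w_e\norm{f^*_e-f^0_e}_2^2\le16\alpha g .
\]
Take $z^\dagger=z^0+\delta(z^*-z^0)$, which is strictly feasible. By convexity, the term $\EE/\mu$ drops by at least $\delta g$. By Fact~\ref{fact:sc}(3), the barriers rise by at most $2\delta M$. The added quadratic is at most $8\alpha\delta^2g=\delta g/2$. Hence
\[
F(z^\dagger)-F(z^0)\le-\delta g/2+2\delta M\le-2\delta M.\qedhere
\]
\end{proof}

\section{Lazy Newton Steps on a Tree}\label{sec:ds}

This section proves Lemma~\ref{lem:ds}.

\subsection{Clusters and Their Moves}

An \emph{item} is an edge of $T$ or a block. There are $N\le M$ items. Item $j$ has a variable $z_j$ and a self-concordant cost $\phi_j$:
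\[
\phi_e(f_e)=\tfrac12\ell_e^2\norm{f_e}_2^2\quad(e\in T),\qquad \phi_i(y_i)=\ip{c_i}{y_i}/\mu+\psi_i(y_i).
\]
Up to a constant, $F$ is $\sum_j\phi_j$ plus one quadratic with Hessian $w_eI$ for each off-tree edge $e$.

Attach each block $i$ to $T$ as a pendant edge at $v(i)$, and apply Fact~\ref{fact:top} to the resulting tree. Above each leaf of the hierarchy, insert a node that has this leaf as its only child. Nodes other than leaves are called \emph{inner}. There are at most $3N$ nodes. Let $h=O(\log M)$ be the largest number of nodes on a root-to-leaf path.

Each item has a \emph{reference point} $\bar z_j$ in the domain of $\phi_j$. A \emph{move} is a vector $\Delta=(\Delta_j)_j$ of changes to the item variables, and $\Delta|_a$ is its restriction to the items of node $a$. We measure moves at the reference points:
\[
\norm\Delta^2=\sum_j\norm{\Delta_j}_{\bar z_j}^2,\qquad \norm\Delta_1=\sum_j\norm{\Delta_j}_{\bar z_j}.
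\]
Orthogonality always refers to the first of these norms. Every item belongs to at most $h$ nodes, so
\begin{equation}\label{eq:levels}
\sum_a\norm{\Delta|_a}^2\le h\norm\Delta^2,\qquad\sum_a\norm{\Delta|_a}\le h\norm\Delta_1 .
\end{equation}

The \emph{divergence} of a move at $v\in V$ is its net inflow along tree edges minus $\sum_{v(i)=v}A_i\Delta_i$. A move is \emph{closed} if its divergence is zero everywhere, so closed moves preserve the equality constraints of~\eqref{eq:main}. A move is \emph{admissible for $a$} if it is supported on $a$ and its divergence is supported on $\partial a$. Restricting such a move to a child $b$ gives a move admissible for $b$. This holds because a vertex interior to $b$ is interior to $a$ and touches no other item.

\begin{definition}\label{def:spaces}
For a leaf $j$, let $\UU_j$ be the space of all moves of item $j$, and let $\CC_j=\{0\}$. For an inner node $a$, define the following.
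\begin{enumerate}
\item $\CC_a$ is the space of closed moves supported on $a$.
\item $\HH_a$ is the orthogonal complement of $\CC_a$ among the moves admissible for $a$.
\item If $|\partial a|=2$, the \emph{spine} of $a$ is the tree path joining its boundary vertices. A \emph{spine move} sends one vector of $\R^k$ along this path.
\item $\UU_a$ is the span of $\HH_a$ and the spine moves, if there are any.
\item $\WW_a=\bigoplus_b\UU_b$, where $b$ ranges over the children of $a$, and $\ZZ_a=\WW_a\cap\CC_a$.
\end{enumerate}
\end{definition}

Divergence is injective on $\HH_a$. Hence $\UU_a$, $\WW_a$ and $\ZZ_a$ all have dimension $O(k)$.

\begin{lemma}\label{lem:nested}
For every inner node $a$ we have $\UU_a\subseteq\WW_a$. Moreover, $\HH_a$ is the orthogonal complement of $\ZZ_a$ among the moves in $\WW_a$ that are admissible for $a$.
\end{lemma}

\begin{proof}
We must show that restriction to a child $b$ maps $\UU_a$ into $\UU_b$. This is trivial if $b$ is a leaf, so let $b$ be inner. The restriction of a move in $\HH_a$ is admissible for $b$ and orthogonal to $\CC_b\subseteq\CC_a$, so it lies in $\HH_b$. The spine of $a$ meets the connected set $b$ in a subpath. If this subpath has an edge, both of its ends touch edges outside $b$, so it is the spine of $b$.

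For the second claim, split an admissible move in $\WW_a$ into its parts in $\HH_a$ and $\CC_a$. The first part lies in $\WW_a$. Hence so does the second, which is therefore in $\ZZ_a$.
\end{proof}

Let $\Pi_a$ be the orthogonal projection onto $\CC_a$.

\begin{lemma}\label{lem:decompose}
Let $\Delta$ be closed. For an inner node $a$, put $\Delta^a=\Pi_a\Delta-\sum_b\Pi_b\Delta$, where $b$ ranges over the children of $a$. Then $\Delta^a\in\ZZ_a$ and $\norm{\Delta^a}\le\norm{\Delta|_a}$. For every node $b$,
\begin{equation}\label{eq:telescope}
\sum_{a\text{ a proper ancestor of }b}\Delta^a|_b=\Delta|_b-\Pi_b\Delta .
\end{equation}
The right side has norm at most $\norm{\Delta|_b}$, and it equals $\Delta|_b$ if $b$ is a leaf.
\end{lemma}

\begin{proof}
The move $\Delta^a$ is the projection of $\Delta|_a$ onto the orthogonal complement of $\bigoplus_b\CC_b$ in $\CC_a$. This gives the norm bound. Its restriction to an inner child $b$ is admissible and orthogonal to $\CC_b$, so $\Delta^a\in\ZZ_a$. The sum in~\eqref{eq:telescope} telescopes along the path from the root, and $\Pi_{\rm root}\Delta=\Delta$. Its value is an orthogonal projection of $\Delta|_b$.
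\end{proof}

\subsection{The State and Its Potential}

We use the parameters
\[
\beta=\frac1{20\alpha},\qquad\gamma=\frac1h,\qquad\eta=\frac{\beta}{8h},\qquad\theta=\frac{\eta}{4h},\qquad\kappa=\frac{\eta\theta}4 .
\]
Note that $(h+1)\theta\le\gamma/4$.

The state consists of the off-tree flows, the reference points, and a \emph{pending move} $p_a\in\UU_a$ for every node $a$. The item variables of the current point $z$ are $\bar z+\sum_ap_a$. Initially $z=z^0$ and all pending moves are zero. The \emph{displacement} of node $a$ is
\[
q_a=\sum_{a'\text{ an ancestor of }a}p_{a'}|_a ,
\]
where $a$ counts as its own ancestor. By Lemma~\ref{lem:nested}, $q_a\in\UU_a$. For a leaf, $q_j=z_j-\bar z_j$. The state is \emph{settled} if $\norm{p_a}\le\theta$ for all $a$, and in that case $\norm{q_a}\le h\theta$ for all $a$.

Let $\hat\phi_j$ be the second-order Taylor polynomial of $\phi_j$ at $\bar z_j$. Let $\hat F$ be $F$ with each $\phi_j$ replaced by $\hat\phi_j$. The potential is
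\[
\Psi=\hat F(z)+\frac\gamma2\sum_a\norm{q_a}^2 ,
\]
and its second term is the viscosity.

We summarize subtrees by quadratic functions $Q_a$ on $\UU_a$ and, for inner nodes, $Q_a^+$ on $\WW_a$. For a leaf $j$ and an inner node $a$ with children $b$, set
\begin{align*}
Q_j(p)&=\hat\phi_j(\bar z_j+p_j+p)+\tfrac\gamma2\norm{p_j+p}^2,\\
Q_a^+(\xi)&=\textstyle\sum_bQ_b(\xi|_b),\\
Q_a(p)&=Q_a^+(p_a+p)+\tfrac\gamma2\norm{p_a+p}^2 .
\end{align*}
The terms of $\Psi$ that belong to proper descendants of $a$ then sum to $Q_a^+(q_a)$. By~\eqref{eq:levels}, the Hessians of $Q_a$ and $Q_a^+$ lie between $0$ and $(1+\gamma h)\norm\cdot^2=2\norm\cdot^2$.

To \emph{inject} $\xi\in\WW_a$ below $a$ means to add $\xi|_b$ to $p_b$ for each child $b$. This adds $\xi$ to $z$, and changes $\Psi$ by $Q_a^+(q_a+\xi)-Q_a^+(q_a)$. The \emph{score} of an inner node is
\[
\sigma_a=\max\{-DQ_a^+(0)[\xi]:\ \xi\in\ZZ_a,\ \norm\xi\le1\},
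\]
where $D$ denotes the derivative. The Hessian bound gives
\begin{equation}\label{eq:stale}
\bigl|DQ_a^+(q_a)[\xi]-DQ_a^+(0)[\xi]\bigr|\le2\norm{q_a}\,\norm\xi .
\end{equation}

\paragraph{Records.}
Each node stores an orthonormal basis of $\UU_a$, written in the bases of its children. In this basis it stores $p_a$, $Q_a$, the divergence map and the spine moves. An inner node also stores $\sigma_a$ and a maximizer. By Lemma~\ref{lem:nested}, a record can be computed from those of the children in $O(k^3)$ time. At a leaf this takes one evaluation and $O(k^3)$ time. A record depends only on the subtree of its node. We keep a list of the nodes whose score exceeds $\eta$.

\subsection{Operations}

A node $a$ may be \emph{opened} when all of its proper ancestors have zero pending move, so that $q_a=p_a$. To open an inner node, inject $p_a$ below it and set $p_a=0$. To open a leaf $j$, set $\bar z_j=z_j$ and $p_j=0$.

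\begin{lemma}\label{lem:open}
Suppose $a$ is not a block leaf, or else that $\norm{p_a}\le\gamma/4$. Then opening $a$ leaves $z$ and all other displacements unchanged. It lowers $\Psi$ by at least $\frac\gamma4\norm{p_a}^2$.
\end{lemma}

\begin{proof}
The first claim is immediate from the definitions. Opening removes the viscosity $\frac\gamma2\norm{p_a}^2$. At an inner node nothing else changes. At a leaf $j$, the term $\hat\phi_j(z_j)$ becomes $\phi_j(z_j)$. The difference is zero for an edge. For a block it is at most $\norm{p_j}^3\le\frac\gamma4\norm{p_j}^2$, by Fact~\ref{fact:sc}(1).

Opening a leaf also changes the norm on item $j$, and hence the spaces of its ancestors. This affects nothing else, because those nodes have zero pending move and zero displacement.
\end{proof}

During a \textsc{Step}, the opened nodes form a set closed under taking ancestors. The \emph{frontier} consists of their unopened children.

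For an off-tree edge $e$ and $\varphi\in\R^k$, let $\Gamma_e\varphi$ be the circulation that sends $\varphi$ across $e$ and back along $T$. Suppose we open exactly those inner nodes to which an end of $e$ is interior. They lie on two paths from the root. The tree path of $e$ meets each inner frontier node either in no edge or in its whole spine. We can therefore apply $\Gamma_e\varphi$ by changing $f_e$ and the pending moves of $O(h)$ frontier nodes.

Let $\hat g_e\in\R^k$ be the gradient at $\varphi=0$ of the resulting change in $\Psi$. It is determined by $e$ and the state before the \textsc{Step}. Let $R_e=w_e+\sum_{e'}\ell_{e'}^2$, where $e'$ ranges over the tree path of $e$. By the Hessian bound, the change in $\Psi$ is at most
\begin{equation}\label{eq:toggle}
\ip{\hat g_e}{\varphi}+R_e\norm\varphi_2^2 .
\end{equation}

\begin{algorithm}
\caption{\textsc{Step}}\label{alg:step}
\begin{algorithmic}[1]
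\If{some inner node $a$ has $\sigma_a>\eta$}\Comment{cluster step}
  \State Let $\xi$ attain $\sigma_a$, and open the path from the root to $a$
  \State Inject $\theta\xi$ below $a$
\ElsIf{$G$ has an off-tree edge}\Comment{cycle step}
  \State Sample $e\notin T$ with probability $\str(e)/\tau$
  \State Open the inner nodes to which an end of $e$ is interior
  \State Apply $\Gamma_e\varphi$ with $\varphi=-\hat g_e/(2R_e)$
\EndIf
\While{some frontier node $b$ has $\norm{p_b}>\theta$}
  \State Open $b$\Comment{forced opening}
\EndWhile
\State Recompute the records of the frontier and opened nodes, bottom-up
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:gains}
Starting from a settled state, \textsc{Step} keeps $z$ strictly feasible and ends in a settled state. A cluster step lowers $\Psi$ by at least $\kappa$. A cycle step on $e$ lowers $\Psi$ by at least $\norm{\hat g_e}_2^2/(4R_e)$. Each forced opening lowers $\Psi$ by at least $\gamma\theta^2/4$ more.
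\end{lemma}

\begin{proof}
The point $z$ changes only by a closed move or a circulation, so the equality constraints are preserved. A cluster step moves each block by at most $\theta$, and a cycle step moves no block. Every block $j$ therefore satisfies $\norm{q_j}\le(h+1)\theta\le\gamma/4$ throughout. By Fact~\ref{fact:sc}(1) it stays inside $K_j$, and Lemma~\ref{lem:open} applies to every opening. Only opened nodes and frontier nodes have their pending moves changed, so the final state is settled.

Consider a cluster step, and let $q_a$ and $Q_a^+$ refer to the state before it. Opening the path does not alter the terms of $\Psi$ below $a$. By~\eqref{eq:stale}, the injection changes $\Psi$ by
\[
Q_a^+(q_a+\theta\xi)-Q_a^+(q_a)\le-\theta\eta+2h\theta^2+\theta^2\le-\frac{\theta\eta}4=-\kappa .
\]
The bound for a cycle step follows from~\eqref{eq:toggle}. The bound for a forced opening is Lemma~\ref{lem:open}.
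\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Building all records takes $\Otil(Mk^3)$ time. The numbers $d_e$ and $R_e$, and the lowest node to which each vertex is interior, are found by lowest common ancestor queries.

A \textsc{Step} touches $O(h)$ nodes, plus $O(1)$ nodes per forced opening, and spends $\Otil(k^3)$ time on each. In a cycle step, the frontier nodes and their boundary vertices form a tree of size $O(h)$. From it we read off the spines on the path of $e$, and $\hat g_e$ comes from their functions $Q_b$ and from the term of $e$ itself. By Lemma~\ref{lem:gains}, a step that lowers $\Psi$ by $X$ makes at most $4X/(\gamma\theta^2)=\Otil(X)$ forced openings.

\textsc{Finish} opens all nodes from the top down. By Lemma~\ref{lem:open} this does not raise $\Psi$. Afterwards $z$ is explicit and $\Psi=F(z)$.
\end{proof}

\section{Progress of a Step}\label{sec:progress}

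We now prove Lemma~\ref{lem:progress}. The first lemma shows that small scores control the true gradient in all closed directions at once.

\begin{lemma}\label{lem:l1}
Suppose the state is settled and all scores are at most $\eta$. Then every closed move $\Delta$ satisfies
\[
|\ip{\nabla F(z)}{\Delta}|\le\frac\beta4\norm\Delta_1.
\]
\end{lemma}

\begin{proof}
Take the moves $\Delta^a$ of Lemma~\ref{lem:decompose}. Inject $t\Delta^a$ below every inner node $a$ simultaneously, and let $\Psi'$ be the derivative of $\Psi$ at $t=0$. We compute $\Psi'$ in two ways.

First, $\Psi'=\sum_aDQ_a^+(q_a)[\Delta^a]$. Since $\ZZ_a$ is a subspace, the score bounds $|DQ_a^+(0)[\xi]|$ for unit vectors $\xi\in\ZZ_a$. By~\eqref{eq:stale} and~\eqref{eq:levels},
\[
|\Psi'|\le(\eta+2h\theta)\sum_a\norm{\Delta|_a}\le\tfrac32\eta h\norm\Delta_1 .
\]

Second, by~\eqref{eq:telescope}, the point $z$ moves with velocity $\Delta$, and each $q_b$ moves with velocity $\Delta|_b-\Pi_b\Delta$. Thus $\Psi'$ equals $\ip{\nabla\hat F(z)}\Delta$ plus the derivative of the viscosity. That derivative has absolute value at most
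\[
\gamma\sum_b\norm{q_b}\,\norm{\Delta|_b}\le\gamma\cdot h\theta\cdot h\norm\Delta_1=h\theta\norm\Delta_1 .
\]

Finally, Fact~\ref{fact:sc}(1) gives
\[
|\ip{\nabla F(z)-\nabla\hat F(z)}\Delta|\le2(h\theta)^2\norm\Delta_1\le h\theta\norm\Delta_1.
\]
The three coefficients sum to $\frac32\eta h+2h\theta\le2\eta h=\beta/4$.
\end{proof}

\begin{lemma}\label{lem:certificate}
Under the same assumptions, every strictly feasible $z'$ satisfies
\[
\Psi-F(z')\le\beta^2(2N+\tau)+\sum_{e\notin T}\frac{\norm{\hat g_e}_2^2}{w_e}.
\]
\end{lemma}

\begin{proof}
Define $g_e\in\R^k$ by $\ip{g_e}\varphi=\ip{\nabla F(z)}{\Gamma_e\varphi}$. The model $\hat F$ is exact on edges, so $\hat g_e-g_e$ is the gradient of the viscosity alone. The tree part of $\Gamma_e\varphi$ has $\norm\cdot_1$-norm $d_e\norm\varphi_2$. All displacements still have norm at most $h\theta$ after the openings of a cycle step. By~\eqref{eq:levels},
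\[
\norm{\hat g_e-g_e}_2\le\gamma\cdot h\theta\cdot hd_e\le\tfrac\beta4d_e .
\]

Let $\varphi_e=f'_e-f_e$ for $e\notin T$, and let $\rho_j=\norm{z_j'-z_j}_{z_j}$ for each item $j$. Both points are feasible, so
\[
z'-z=\sum_{e\notin T}\Gamma_e\varphi_e+\Delta
\]
for a closed move $\Delta$. By the triangle inequality and Fact~\ref{fact:sc}(1),
\[
\norm\Delta_1\le2\sum_j\rho_j+\sum_{e\notin T}d_e\norm{\varphi_e}_2.
\]
Lemma~\ref{lem:l1} now gives
\[
-\ip{\nabla F(z)}{z'-z}\le\beta\sum_j\rho_j+\sum_{e\notin T}\bigl(\norm{\hat g_e}_2+\beta d_e\bigr)\norm{\varphi_e}_2 .
\]
On the other hand, by Fact~\ref{fact:sc}(2),
\[
F(z')\ge F(z)+\ip{\nabla F(z)}{z'-z}+\sum_j\omega(\rho_j)+\frac12\sum_{e\notin T}w_e\norm{\varphi_e}_2^2 .
\]
Combine the last two inequalities, and maximize over each $\rho_j$ and each $\norm{\varphi_e}_2$. Using~\eqref{eq:omega} and $d_e^2/w_e\le\str(e)$, we obtain
\[
F(z)-F(z')\le\beta^2N+\sum_{e\notin T}\frac{(\norm{\hat g_e}_2+\beta d_e)^2}{2w_e}\le\beta^2(N+\tau)+\sum_{e\notin T}\frac{\norm{\hat g_e}_2^2}{w_e}.
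\]
It remains to compare $\Psi$ with $F(z)$. The Taylor errors and the viscosity give
\[
\Psi-F(z)\le N(h\theta)^3+\tfrac\gamma2\cdot3N(h\theta)^2\le\beta^2N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
By Lemma~\ref{lem:gains}, the state is settled between steps. If some score exceeds $\eta$, the step lowers $\Psi$ by at least $\kappa$. Since $\kappa\le\delta M$, we are done in this case.

Otherwise, apply Lemma~\ref{lem:certificate} with $z'=z^\dagger$. We have $\beta^2(2N+\tau)\le10\alpha\beta^2M\le\delta M/2$, and therefore
\[
\sum_{e\notin T}\frac{\norm{\hat g_e}_2^2}{w_e}\ge\frac{\delta M}2 .
\]
In particular, an off-tree edge exists. Since $R_e\le w_e+d_e^2\le2\str(e)w_e$, a cycle step on $e$ lowers $\Psi$ by at least
\[
X_e:=\frac{\norm{\hat g_e}_2^2}{8\str(e)w_e}.
\]
If some $X_e$ is at least $\delta M$, then $\E[\min\{X,\delta M\}]\ge\delta M/\tau\ge\delta/(8\alpha)$. If not, then
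\[
\E[\min\{X,\delta M\}]\ge\sum_{e\notin T}\frac{\str(e)}\tau X_e\ge\frac{\delta M}{16\tau}\ge\frac\delta{128\alpha}.
\]
Both bounds are at least $\kappa=\beta^2/(1024h^3)$.
\end{proof}

\section{Applications and Limits}

\begin{proof}[Proof of Corollary~\ref{cor:compete}]
Give vertex $v$ one block, with $K_v=\{y>0:\ip{\mathbf 1}y<t_v\}$, $A_v=I$ and $c_v=0$. Use the logarithmic barrier, which has $\nu_v=k+1$ and is evaluated in $O(k^2)$ time. Then $M=O(m+nk)$.

Start from $y_v^0=t_v\sum_us_u/\sum_ut_u$, and route the resulting demands along any spanning tree. All slacks are inverse-polynomially large and the initial energy is polynomially bounded. Since $\EE^*\ge0$, both $U$ and $D$ can be taken polynomially bounded.

If no vertex starts above its capacity, the zero flow is optimal. Otherwise, by integrality, some vertex must send out at least one unit, so $\EE^*\ge\min_er_e/(2m^2k)$. Theorem~\ref{thm:main} with accuracy $\eps/\operatorname{poly}(M)$ thus gives relative error $\eps$.
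\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potential}]
Add a vertex $o$, and join every $v$ to it by an edge $vo$ of resistance $1/\lambda$. Give $o$ one block with $A=I$ and $c=0$. Its set is a ball about the origin, of polynomial radius exceeding $\sum_i\sup_{K_i}\norm{A_iy}_2$. The constraint at $o$ then imposes nothing. Take $s=0$. Start from the points $y_i^0$, routing the flow along the new edges.

Let $L$ be the Laplacian of $G$, acting on each commodity. Let $Ay$ be the vector with entries $\sum_{v(i)=v}A_iy_i$. For fixed $y$, the least energy is $\frac12(Ay)^\top(L+\lambda I)^{-1}Ay$. It is attained by the electrical flow of the potentials $x(y)=-(L+\lambda I)^{-1}Ay$, with $x_o=0$.

By the minimax theorem, the minimum of~\eqref{eq:potential} is $-\EE^*$, and $x^*=x(y^*)$ for any optimal $y^*$. The optimal flow therefore satisfies $f^*_{vo}=\lambda x_v^*$. Given the output $(f,y)$ of Theorem~\ref{thm:main}, put $x_v=f_{vo}/\lambda$. First-order optimality gives
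\[
\frac\lambda2\norm{x-x^*}_2^2\le\EE(f,y)-\EE^*.
\]
Accuracy $\eps^2/\operatorname{poly}(M)$ is thus enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Introduce variables for partial sums, so that every inequality has at most three variables. This increases the size by a constant factor.

For each variable, create a vertex with $X_v=\{x:x^1=x^2=x^3\}$. For each inequality, create a vertex whose set $X_v$ is that inequality, written in the coordinates of $\R^3$. In graph $j$, join this vertex to the vertex of the inequality's $j$-th variable, if it has one.

The energy is zero exactly when every such coordinate agrees with the variable it represents. Points of zero energy therefore correspond to solutions of the system.
\end{proof}

\begin{thebibliography}{BCKLMPS24}

\bibitem[AHLT05]{AHLT05} S.~Alstrup, J.~Holm, K.~de Lichtenberg and M.~Thorup. Maintaining information in fully dynamic trees with top trees. \emph{ACM Transactions on Algorithms}, 2005.

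\bibitem[BCKLMPS24]{BCKLMPS24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg and S.~Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow and more via duality. \emph{FOCS}, 2024.

\bibitem[BEGL19]{BEGL19} R.~Becker, Y.~Emek, M.~Ghaffari and C.~Lenzen. Distributed algorithms for low stretch spanning trees. \emph{DISC}, 2019.

\bibitem[CKLPPS22]{CKLPPS22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.

\bibitem[CPW21]{CPW21} L.~Chen, R.~Peng and D.~Wang. $\ell_2$-norm flow diffusion in near-linear time. \emph{FOCS}, 2021.

\bibitem[CY24]{CY24} L.~Chen and M.~Ye. High-accuracy multicommodity flows via iterative refinement. \emph{ICALP}, 2024.

\bibitem[DJLPY22]{DJLPY22} S.~Dong, H.~Jiang, Y.~T. Lee, S.~Padmanabhan and G.~Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. \emph{NeurIPS}, 2022.

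\bibitem[DKZ22]{DKZ22} M.~Ding, R.~Kyng and P.~Zhang. Two-commodity flow is as hard as linear programming. \emph{ICALP}, 2022.

\bibitem[DLY21]{DLY21} S.~Dong, Y.~T. Lee and G.~Ye. A nearly-linear time algorithm for linear programs with small treewidth: A multiscale representation of robust central path. \emph{STOC}, 2021.

\bibitem[EMP05]{EMP05} T.~Evgeniou, C.~A. Micchelli and M.~Pontil. Learning multiple tasks with kernel methods. \emph{Journal of Machine Learning Research}, 2005.

\bibitem[FWY20]{FWY20} K.~Fountoulakis, D.~Wang and S.~Yang. $p$-norm flow diffusion for local graph clustering. \emph{ICML}, 2020.

\bibitem[KLPSS16]{KLPSS16} R.~Kyng, Y.~T. Lee, R.~Peng, S.~Sachdeva and D.~A. Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. \emph{STOC}, 2016.

\bibitem[KMPS26]{KMPS26} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg and A.~Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.

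\bibitem[KOSZ13]{KOSZ13} J.~A. Kelner, L.~Orecchia, A.~Sidford and Z.~A. Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. \emph{STOC}, 2013.

\bibitem[KZ17]{KZ17} R.~Kyng and P.~Zhang. Hardness results for structured linear systems. \emph{FOCS}, 2017.

\bibitem[LW26]{LW26} J.~Li and A.~Wice. Maximum flow without the outer IPM. arXiv:2608.17384, 2026.

\bibitem[LXYZ26]{LXYZ26} R.-H. Li, Q.~Xu, Y.~Yang and J.~Zhou. Nearly optimal Personalized PageRank computation. arXiv:2610.06959, 2026.

\bibitem[Nes04]{Nes04} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.

\bibitem[NN94]{NN94} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem[ST14]{ST14} D.~A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM Journal on Matrix Analysis and Applications}, 2014.

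\bibitem[WY26]{WY26} Z.~Wei and M.~Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339, 2026.

\bibitem[Yos26]{Yos26} Y.~Yoshida. Solving hypergraph Laplacian systems in almost-linear time. arXiv:2604.27651, 2026.

\bibitem[Zho26]{Zho26} B.~Zhou. Accelerated local algorithms for personalized and regularized PageRank. arXiv:2609.14918, 2026.

\end{thebibliography}

\end{document}
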